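\documentclass[12pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{X}{X}[section]
\newtheorem{theorem}[X]{Theorem}
\newtheorem{proposition}[X]{Proposition}
\newtheorem{lemma}[X]{Lemma}
\newtheorem{corollary}[X]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[X]{Definition}
\newtheorem{plain}[X]{}
\newtheorem{remark}[X]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\Af{\mathbb{A}_f}
\newcommand\mot{\mathrm{mot}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Coker{\operatorname{Coker}}
\newcommand\im{\operatorname{Im}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\rank{\operatorname{rank}}
\newcommand\dlog{\operatorname{dlog}}

\begin{document}
\title{Special Values of the Zeta Functions of Arbitrary Varieties}
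\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach motivic cohomology groups with compact support to every variety over
a finite field. We show that the Tate conjecture for smooth projective
varieties implies the special value formula of Milne and Ramachandran for
these groups: always up to a power of $p$, and exactly whenever the Hodge
numbers occurring in the formula are finite. Neither Beilinson's conjecture nor
resolution of singularities is assumed.
\end{abstract}

\maketitle
\tableofcontents

\subsection*{Introduction}

Let $V$ be a smooth projective variety over $\F_q$ for which the groups
$H^i(V,W\Omega^{\le r-1})$ are finitely generated over $W$. Assuming the Tate
conjecture, Milne and Ramachandran (2004, Theorem 10.7) attach to $V$ finitely
generated groups with a spectral sequence
\begin{equation}\label{e1}
H^i(\Gamma_0,H^j_{\mot}(\bar V,\Z(r)))\Longrightarrow H^{i+j}_{\mot}(V,\Z(r)),
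\end{equation}
and they prove that
\begin{equation}\label{e2}
\zeta(V,s)\sim\pm\chi^\times(V,\Z(r))\cdot q^{\chi(V,\mathcal O,r)}\cdot
(1-q^{r-s})^{\rho}\quad\text{as }s\to r.
\end{equation}
In this formula, $\chi^\times$ is the multiplicative Euler characteristic of the
complex that the groups $H^i_{\mot}(V,\Z(r))$ form under cup product with a
generator of $H^1(\Gamma_0,\Z)$, the integer $\rho$ is
$\sum(-1)^i i\rank H^i_{\mot}(V,\Z(r))$, and
\begin{equation}\label{e3}
\chi(V,\mathcal O,r)=\sum_{0\le i\le r}\sum_j(-1)^{i+j}(r-i)\,h^{ij}(V),
\end{equation}
where the $h^{ij}(V)$ are the Hodge numbers. One stated aim of their project is
to obtain (\ref{e2}) for all varieties from the Tate conjecture for smooth
projective ones.

In this paper we define groups $H^i_{\mot}(V,\Z(r))$ satisfying (\ref{e1}) for
every separated scheme $V$ of finite type over $\F_q$ and every $r\in\Z$. They
are groups with compact support, and their definition requires no conjecture.
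Following Geisser (2006), we take $h^{ij}(V)$ to be the dimension of the
eh-cohomology group $H^j_c(V,\Omega^i)$; we show that this is the usual Hodge
number when $V$ is smooth and complete. Now assume the Tate conjecture in the
single codimension $r$, for smooth projective varieties of dimension at most
$\dim V$. We prove the following (Theorem \ref{main}).
\begin{itemize}
\item The groups $H^i_{\mot}(V,\Z(r))$ are finitely generated, apart possibly from
$p$-torsion of finite exponent. The order of $\zeta(V,s)$ at $r$ is $\rho$, and
(\ref{e2}) holds up to a power of $p$.
\item If the numbers $h^{ij}(V)$ in (\ref{e3}) are finite, then the groups are
finitely generated and (\ref{e2}) holds exactly.
\end{itemize}
Conversely, finite generation implies the Tate conjecture (\ref{converse}).

For smooth projective varieties, (\ref{e2}) goes back to Milne (1986), and its
Weil-\'etale form to Lichtenbaum (2005) and Geisser (2004). For arbitrary
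varieties the closest result is that of Geisser (2006). He proves (\ref{e2}) for
his arithmetic cohomology groups under three hypotheses: the Tate conjecture,
Beilinson's conjecture that rational and numerical equivalence agree up to
torsion, and a strong form of resolution of singularities. Milne and
Ramachandran (2013, 2015) treat motivic complexes, again under the conjectures
of Tate and Beilinson. For a smooth projective variety one can avoid Beilinson's
conjecture by dividing out the uniquely divisible subgroups. This operation is
not exact, and the surjectivity of the cycle maps for open varieties already
implies Beilinson's conjecture (Jannsen 1990; Balkan and Schreieder 2024).
Therefore we change the groups. We replace rational motivic cohomology with a
complex built from algebraic cohomology classes, and glue this complex to the
ad\`elic realization. The idea of such a gluing is that of Milne and
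Ramachandran (2004), and the complex is computed by the weight complex of Gillet
and Soul\'e (2009).

The $p$-part of (\ref{e2}) has been studied recently by Hyslop (2024) and Mondal
(2025), who remove the semisimplicity hypothesis from Milne's theorem. Hyslop
also treats varieties that can be assembled from smooth complete ones by
abstract blow-ups, and he singles out the comparison of the Zariski and cdh
cohomology of $\Omega^i$ as a missing ingredient. We prove the comparison, in its
eh form, in \S1, starting from theorems of Elmanto and Morrow (2023). In \S2 we
show that eh crystalline cohomology descends along finite coverings up to
torsion of finite exponent; this lets alterations take the place of
resolutions. The groups are defined in \S3, and (\ref{e2}) is proved in \S\S4,5.

In one respect we fall short of the aim stated above: we do not prove that the
numbers $h^{ij}(V)$ are finite for every $V$. They are finite when $\dim V\le3$,
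and in general if function fields have smooth complete models (\ref{finite}).
Perry and Schreieder (2026) sketch a proof of resolution in large
characteristic, and they report that an anonymous formal proof in every
characteristic has been released. Granting that result, the Tate conjecture
implies (\ref{e2}) for all varieties. Nothing below depends on it.

\subsection*{Notations}

We write $k=\F_q$, $q=p^a$. The extension of $k$ of degree $n$ in an algebraic
closure $\F$ is $k_n$, and $\Gamma_0\cong\Z$ is the group of automorphisms of $\F$
generated by $x\mapsto x^q$. The canonical generator of $H^1(\Gamma_0,\Z)$, and
its image in $H^1(k,\Z_l)$, are denoted $e$. The letter $l$ stands for any prime,
and $\ell$ for a prime other than $p$; $|l|_l=l^{-1}$, and
$\Af=\Q\otimes\hat\Z$.

A \emph{variety} is a separated scheme of finite type over $k$. Thus $V_{k_n}$ is
again a variety over $k$, and every variety can be regarded as one over $\F_p$.
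For a smooth projective variety $Y$, the Tate conjecture in codimension $r$ is the
following statement (Tate 1994, 2.9).
\begin{description}
\item[$T^r(Y)$] The order of the pole of $\zeta(Y,s)$ at $s=r$ equals the rank of
the group of cycles of codimension $r$ on $Y$ modulo numerical equivalence.
\end{description}
When $\zeta(V,s)$ has order $\rho$ at $r$, we let $\zeta^*(V,r)\in\Q^\times$ be the
limit of $\zeta(V,s)(1-q^{r-s})^{-\rho}$ as $s\to r$.

Complexes are regarded as objects of derived $\infty$-categories, so that fibres,
cones, and limits are functorial. A group has \emph{finite exponent} if it is
killed by a nonzero integer. The order of a finite group $M$ is $[M]$, and
$z(f)=[\Ker f]/[\Coker f]$ when both groups are finite. If two of $z(f)$, $z(g)$,
$z(gf)$ are defined, then all three are, and $z(gf)=z(g)z(f)$.

\section{Differential Forms and the eh-Topology}

\subsection{Review}

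\begin{plain}\label{eh}
The eh-topology (Geisser 2006, \S\S2,3) is generated by the \'etale coverings and
the abstract blow-ups. For a complex of presheaves $F$, we let $R\Gamma(X,F)$
denote the hypercohomology of the associated complex of eh-sheaves. When $V$ is
open in a complete variety $X$ with complement $Z$, the fibre $R\Gamma_c(V,F)$ of
$R\Gamma(X,F)\to R\Gamma(Z,F)$ depends only on $V$. The presheaves that we sheafify
for this topology come from functors on rings that commute with filtered direct
limits, and the resulting complexes of sheaves are bounded below. We use the
following facts.
\begin{enumerate}
\item The strictly henselian valuation rings $R$ form a conservative family of
points, the stalk of $F$ at $R$ being $F(R)$, and $R\Gamma(-,F)$ commutes with
filtered direct limits of rings (Gabber and Kelly 2015; cf.\ Elmanto et al.\
2021).
\item The cohomology of a variety of dimension $d$ can be computed on the site of
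varieties of dimension $\le d$ (Geisser 2006, \S3). For $p$-primary torsion
sheaves it vanishes in degrees $>d+1$, because the cdh-cohomological dimension
is at most $d$ and a henselian local $\F_p$-algebra has $p$-cohomological
dimension at most $1$.
\item For $m$ prime to $p$, the eh and \'etale cohomology groups of
$\mu_m^{\otimes r}$ agree (ibid.).
\end{enumerate}
\end{plain}

\begin{plain}\label{cs}
Every $\F_p$-algebra $A$ has an inverse Cartier operator, and hence a complex
\[
S^j(A)=\bigl(\Omega^j_A\xrightarrow{\,C^{-1}-1\,}\Omega^j_A/d\Omega^{j-1}_A\bigr)
\]
in degrees $0$ and $1$. The algebra is \emph{Cartier smooth} if its cotangent
complex over $\F_p$ is a flat module in degree zero and $C^{-1}$ maps each
$\Omega^j_A$ isomorphically onto $H^j(\Omega_A^\bullet)$. By theorems of Gabber and
Gabber--Ramero, valuation rings are Cartier smooth, and hence so are the
localizations of smooth algebras over them. Kelly and Morrow (2021, \S2) extend
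the structure theory of the de Rham--Witt complex to Cartier smooth algebras.
We need the following consequences of their results, in which $LW\Omega$ is the
derived de Rham--Witt complex.
\begin{enumerate}
\item For $A$ Cartier smooth, $H^i(LW\Omega_A/p^n)\cong W_n\Omega^i_A$, naturally in
$A$.
\item For a valuation ring $R$ with field of fractions $K$, the map
$W_n\Omega^i_R\to W_n\Omega^i_K$ is injective.
\item For $A$ local and Cartier smooth, there is a natural map
$\dlog\colon K_j(A)\to W_n\Omega^j_A$ sending $\{b_1,\dots,b_j\}$ to
$\dlog[b_1]\cdots\dlog[b_j]$.
\end{enumerate}
A map from the spectrum of a valuation ring to a variety of dimension $\le d$
factors through a valuation ring of transcendence degree $\le d$. By (b), the
eh-sheaves $W_n\Omega^i$ with $i>d$ therefore vanish on such varieties.
\end{plain}

\begin{plain}\label{nyg}
Let $\mathcal N^r$ be the $r$th step of the Nygaard filtration on $LW\Omega$ (Bhatt,
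Morrow, and Scholze 2019, \S8), with $\mathcal N^r=LW\Omega$ for $r\le0$. There are
maps $\iota,\varphi_r\colon\mathcal N^r\to LW\Omega$. The first is the canonical map,
$\varphi_0=\varphi$ is induced by the absolute Frobenius, and $\varphi_r$ restricts to
$p\varphi_{r+1}$ on $\mathcal N^{r+1}$. The cone of $\mathcal N^{r+1}\to\mathcal N^r$ has
a finite filtration with quotients $L\Omega^i[-i]$, $0\le i\le r$. The fibre of
$\iota-\varphi_r$ is the syntomic complex. On Cartier smooth algebras, its
reduction modulo $p^n$ is the \'etale cohomology of $W_n\Omega^r_{\log}[-r]$, which
for $n=1$ is $S^r[-r]$.
\end{plain}

\begin{definition}\label{defD}
For a variety $V$, put
\[
D^r(V)=R\varprojlim_n R\Gamma_c(V,\mathcal N^r/p^n),\qquad D(V)=D^0(V),
\]
and let $R\Gamma_c(V,\Z_p(r))$ be the fibre of
$\iota-\varphi_r\colon D^r(V)\to D(V)$. For $\ell\ne p$, $R\Gamma_c(V,\Z_\ell(r))$ is
$\ell$-adic \'etale cohomology with compact support. We put
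$R\Gamma_c(V,\hat\Z(r))=\prod_lR\Gamma_c(V,\Z_l(r))$ and
$h^{ij}(V)=\dim_kH^j_c(V,\Omega^i)\le\infty$.
\end{definition}

These complexes are bounded, by (\ref{eh}b) and (\ref{cs}), and they depend only
on the scheme $V$. Since $L\Omega^i$ and $\Omega^i$ have the same stalks, the cone of
$D^{r+1}(V)\to D^r(V)$ has a finite filtration with quotients
\begin{equation}\label{e4}
R\Gamma_c(V,\Omega^i)[-i],\qquad 0\le i\le r.
\end{equation}

\subsection{Smooth varieties}

Elmanto and Morrow (2023) identify the cdh sheafification of syntomic cohomology
modulo $p$ with its eh sheafification. They prove that it satisfies the
projective bundle formula on all quasi-compact quasi-separated $\F_p$-schemes
(ibid.\ \S5), and that it agrees with syntomic cohomology on smooth varieties
(ibid.\ 6.5).

\begin{lemma}\label{line}
The map $S^j(A)\to R\Gamma(\Spec A,S^j)$ is a quasi-isomorphism when $A$ is smooth
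over $k$, and when $A=R[t]$ for a valuation ring $R$ over $\F_p$.
\end{lemma}

\begin{proof}
The first case has just been recalled. For the second we borrow a device from
Deligne's proof of the finiteness theorems in SGA $4\frac12$. Let $E$ be the cone
of the map from syntomic cohomology modulo $p$, in any weight, to its eh
sheafification. It is an \'etale sheaf that commutes with filtered direct limits
of rings, and so it vanishes on valuation rings. We may suppose that $R$ has
finite rank, and we show by induction on the rank that all Zariski stalks of $E$
on $\mathbb P^1_R$ are zero.

By induction, this is true outside the closed fibre. It is true at the generic
point of the closed fibre, where the local ring is a valuation ring. As the space
$\mathbb P^1_R$ is noetherian, the cohomology sheaves of $E$ are then direct sums of
skyscraper sheaves, and $H^i(E(\mathbb P^1_R))=\bigoplus_xH^i(E_x)$. Syntomic
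cohomology also satisfies the projective bundle formula (Bhatt and Lurie 2022,
\S9.1). Hence $E(\mathbb P^1_R)=0$, and every $E_x$ is zero.
\end{proof}

\begin{theorem}\label{smooth}
For a smooth variety $Y$, the map from the Zariski cohomology of $\Omega^i_Y$ to
$R\Gamma(Y,\Omega^i)$ is a quasi-isomorphism.
\end{theorem}

\begin{proof}
We may take $Y=\Spec A$. For a bounded complex $F$ of functors on $k$-algebras,
let $\varepsilon(F)$ be the cone of $F(A)\to R\Gamma(\Spec A,F)$. It is bounded below,
it takes short exact sequences to triangles, and it is zero if $F$ is acyclic on
Cartier smooth algebras. We have to show that $\varepsilon(\Omega^i)=0$.

The functor $B\mapsto R\Gamma(\Spec B[t],S^j)$ satisfies eh-descent. By Lemma
\ref{line}, it agrees with $B\mapsto S^j(B[t])$ on valuation rings and on $A$.
Therefore $\varepsilon$ vanishes on $B\mapsto S^j(B[t])$.

Grade $\Omega^j_{B[t]}$ by giving $t$ and $dt$ degree one. Since $C^{-1}$ multiplies
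degrees by $p$, the terms of degrees $1,p,p^2,\ldots$ form a direct summand
$T^j(B)$ of $S^j(B[t])$, and so $\varepsilon(T^j)=0$. Write
\[
(\omega,\eta)_b=t^{p^b}(\omega+\dlog t\wedge\eta),\qquad
\omega\in\Omega^j_B,\quad\eta\in\Omega^{j-1}_B,\quad b\ge0.
\]
Then $C^{-1}(\omega,\eta)_b=(C^{-1}\omega,C^{-1}\eta)_{b+1}$. For $b\ge1$, the form
$(\omega,\eta)_b$ is exact if and only if $\omega$ and $\eta$ are, whereas
$(\omega,\eta)_0$ is exact if and only if $\omega=d\eta$. Define
\[
u(\omega,\eta)_b=(\omega,0)_{b+1},\qquad
v(\omega,\eta)_b=\begin{cases}(0,\eta)_{b-1}&b\ge1,\\0&b=0.\end{cases}
\]
Both maps preserve exact forms and commute with $C^{-1}$. (For $v$ and $b=0$, note
that $(0,C^{-1}\eta)_0$ is exact because $C^{-1}\eta$ is closed.) Thus they are
endomorphisms of $T^j$. From the description of the exact forms we see that
$\Ker u=\im v$, and that $\Ker v/\im u$ is the complex
\[
\Omega^j_B\oplus\Omega^{j-1}_B\longrightarrow\Omega^j_B\oplus H^{j-1}(\Omega^\bullet_B),
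\qquad(\omega,\eta)\mapsto(d\eta-\omega,\,C^{-1}\eta).
\]
This is acyclic when $B$ is Cartier smooth. Putting $U^j=\im u$, we find that
\[
\varepsilon(U^j)\cong\varepsilon(\Ker u)[1]=\varepsilon(\im v)[1]
\cong\varepsilon(\Ker v)[2]\cong\varepsilon(U^j)[2].
\]
As $\varepsilon(U^j)$ is bounded below, it is zero.

The terms with $b\ge1$ form a subcomplex of $T^j$ isomorphic to
$U^j\oplus U^{j-1}$. The quotient is the complex
$\Omega^j\oplus\Omega^{j-1}\to\Omega^j$, $(\omega,\eta)\mapsto d\eta-\omega$, which is
quasi-isomorphic to $\Omega^{j-1}$. Hence $\varepsilon(\Omega^{j-1})=0$ for every $j$.
\end{proof}

\begin{corollary}\label{crys}
For a smooth complete variety $Y$, the $h^{ij}(Y)$ are the usual Hodge numbers, and
$D(Y)$ is the crystalline cohomology of $Y$ over $W(k)$.
\end{corollary}

\begin{proof}
The second statement can be checked modulo $p$, where it follows from the theorem
and the conjugate filtration.
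\end{proof}

\section{Descent}

\subsection{Theories with finite descent}

By a \emph{theory} we mean a contravariant functor $\Phi$ from complete varieties
to complexes, uniformly bounded below, that sends the empty variety to zero and
abstract blow-up squares to cartesian squares. As in (\ref{eh}), a theory extends
to all varieties: $\Phi(V)$ is the fibre of $\Phi(X)\to\Phi(X\smallsetminus V)$ for any
completion $X$ of $V$. The extension is contravariant for proper maps, and there
is a triangle
\begin{equation}\label{e5}
\Phi(V\smallsetminus Z)\to\Phi(V)\to\Phi(Z)
\end{equation}
for each closed $Z\subset V$.

\begin{definition}\label{fd}
A theory $\Phi$ has \emph{finite descent} if the following maps have kernel and
cokernel of finite exponent for each $i$:
\begin{enumerate}
\item $H^i\Phi(U)\to H^i\Phi(U')$, for $U'\to U$ finite, surjective, and radicial;
\item $H^i\Phi(U)\to H^i\Phi(U')^G$, for $U'\to U$ a finite \'etale Galois covering with
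group $G$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{dev}
Let $\Phi$ have finite descent, and let $\mathcal S$ be a Serre class of modules
containing those of finite exponent. If the cohomology of $\Phi(Y)$ lies in
$\mathcal S$ for all smooth projective $Y$ of dimension $\le d$, then the same is
true for all varieties of dimension $\le d$.
\end{lemma}

\begin{proof}
We use induction on $d$. By (\ref{e5}), it suffices to treat one nonempty open
subset $U$ of each integral projective variety $X$ of dimension $d$. According to de
Jong (1997, 5.15), there is a smooth projective $Y$ with a faithful action of a
finite group $G$, and a $G$-invariant alteration $Y\to X$ with $k(Y)^G$ purely
inseparable over $k(X)$. For $U$ small enough, $G$ acts freely on its inverse image
$U'$, and $U'/G\to U$ is finite, surjective, and radicial. The statement holds for
$U'$ by induction and (\ref{e5}), hence for $U'/G$, and hence for $U$.
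\end{proof}

In particular, a morphism of $\Q$-linear theories with finite descent is a
quasi-isomorphism in dimensions $\le d$ if it is one on the smooth projective
varieties of dimension $\le d$ (apply the lemma to its cone).

\subsection{The proper topology}

Give the category of complete varieties the topology whose coverings are the
finite surjective families. For an algebraically closed field $K\supset k$, let
$F_K=\varinjlim F(X)$, the limit being over the maps $\Spec K\to X$. Because
$K$-points lift along surjections, this is a stalk functor. These stalks form a
conservative family, because a proper morphism whose image contains the generic
points is surjective. By de Jong's theorem, $F_K$ can be computed using only smooth
projective $X$. For a presheaf of complexes $\Phi$, uniformly bounded below, let
$\Phi^\sharp(X)$ be the hypercohomology of $X$ with values in the associated complex
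of sheaves.

\begin{plain}\label{GS}
Every hypercovering of a complete variety $X$ is refined by one, $Y_\bullet\to X$,
whose terms are smooth and projective. Gillet and Soul\'e (2009, \S5; see also
Bondarko 2011) prove that the complex of Chow motives with $\Q$-coefficients
defined by such a $Y_\bullet$ is homotopy equivalent to a bounded complex, and that
its augmentation is a homotopy equivalence when $X$ is smooth and projective.
\end{plain}

\begin{proposition}\label{sharp}
Let $\Phi$ be a presheaf of complexes of $\Q$-vector spaces on the complete
varieties, uniformly bounded below.
\begin{enumerate}
\item The functor $\Phi^\sharp$ is a theory with finite descent.
\item Suppose that the restriction of each $H^i\Phi$ to smooth projective varieties
extends to an additive functor on Chow motives. Then $\Phi(Y)\cong\Phi^\sharp(Y)$ for
$Y$ smooth and projective.
\item If, in addition, $\Phi$ is a theory with finite descent, then
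$\Phi\cong\Phi^\sharp$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\Q_X$ be the free sheaf of $\Q$-vector spaces on $X$. For $Z$ closed in $X$
with complement $V$, the fibre of $\Phi^\sharp(X)\to\Phi^\sharp(Z)$ is
$R\Hom(\Q_X/\Q_Z,\Phi^\sharp)$, and the stalk of $\Q_X/\Q_Z$ at $K$ has basis $V(K)$. This
set does not depend on $X$. It is unchanged by a finite surjective radicial map,
and $U(K)=U'(K)/G$ for a Galois covering.

(b) By Verdier's hypercovering theorem, the cohomology of $Y$ with values in the
sheaf associated with $H^i\Phi$ is the direct limit of the cohomology of the complexes
$H^i\Phi(Y_\bullet)$. By (\ref{GS}), this is $H^i\Phi(Y)$, placed in degree zero.

(c) Apply Lemma \ref{dev}.
\end{proof}

\subsection{Descent for crystalline cohomology}

The eh-sheaves $W_n\Omega^i$ do not satisfy descent for ramified coverings, and the
point of this subsection is to bound the failure independently of $n$. Recall
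(Illusie 1979, I) that the absolute Frobenius acts on $W_\bullet\Omega^i$ as $p^iF$,
and that $FV=VF=p$. Hence its kernel and cokernel on $W_n\Omega^i_A$ are killed by
$p^{i+1}$, for every $\F_p$-algebra $A$.

\begin{lemma}\label{trace}
Let $R\subset R'$ be valuation rings over $\F_p$ whose fields of fractions form an
extension $K'/K$ of finite degree $m$.
\begin{enumerate}
\item The kernel of $W_n\Omega^i_R\to W_n\Omega^i_{R'}$ is killed by $m^{i+1}$, and it is
zero if $K'/K$ is separable.
\item If $K'/K$ is Galois with group $G$ and $R'$ is integral over $R$, then
$\sum_{g\in G}g$ maps $W_n\Omega^i_{R'}$ into $W_n\Omega^i_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (\ref{cs}b) we may replace the rings with their fields of fractions. A
separable extension induces an injection. For a purely inseparable extension of
degree $p^b$, the $b$th power of the Frobenius of $K$ factors through $K'$.

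(b) The kernel of $W_{s+1}\Omega^i\to W_s\Omega^i$ is $V^s\Omega^i+dV^s\Omega^{i-1}$, and
$\Omega^1_{R'}$ is generated as a module by the forms $\dlog b$ with $b$ a unit. As
$\sum g$ commutes with $V$ and $d$, it suffices to treat
\[
\omega=[c]\dlog[b_1]\cdots\dlog[b_i],\qquad c\in R',\quad b_j\in R'^\times.
\]
We express $\omega$ through a symbol, in the manner of Bloch (1977). Let $B$ be a
finitely generated $R$-subalgebra of $R'$ that contains $c$ and the $b_j^{\pm1}$ and
has field of fractions $K'$. It is finite and torsion-free over $R$, and so it is
free. Let $P$ be the localization of $R[t]$ at $(\mathfrak m_R,t)$, and let
$\xi\in K_{i+1}(P)$ be the transfer of
\[
\{1-ct,b_1,\dots,b_i\}\in K_{i+1}(B\otimes_RP).
\]
The image of $\xi$ in $K_{i+1}(K'(t))$ is the sum of the conjugates of this symbol.
Hence $\dlog\xi\in W_n\Omega^{i+1}_P$ (see \ref{cs}c) has image
\[
\sum\nolimits_g\dlog[1-g(c)t]\,\dlog[gb_1]\cdots\dlog[gb_i]
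\]
in $W_n\Omega^{i+1}_{K'(t)}$. For each $\F_p$-algebra $A$ there is a residue map
$W_n\Omega^{\bullet+1}_{A((t))}\to W_n\Omega^\bullet_A$, which is natural in $A$ and linear
over $W_n\Omega_A^\bullet$ (R\"ulling 2007, \S2, together with Costeanu 2008 when $p=2$).
It sends $[t]^{-1}\dlog[1-ct]$ to $-[c]$, as one checks on ghost components in the
universal case. Therefore the residue of $[t]^{-1}\dlog\xi$ is an element of
$W_n\Omega^i_R$ whose image in $W_n\Omega^i_{K'}$ is $\pm\sum g\omega$. Now apply (\ref{cs}b)
to $R'$.
\end{proof}

\begin{proposition}\label{Ddesc}
The theory $D$ has finite descent.
\end{proposition}

\begin{proof}
Write $\mathcal W=LW\Omega/p^n$; its cohomology sheaves are the $W_n\Omega^i$. The
absolute Frobenius acts on these with kernel and cokernel killed by $p^{i+1}$, and so
it acts on each $H^jD(V)$ with kernel and cokernel of finite exponent. For $U'\to U$
as in (\ref{fd}a), there is a morphism $U\to U'$ such that both composites are powers
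of the absolute Frobenius. This proves (a).

Let $U'\to U$ be as in (\ref{fd}b). Extend it to a finite $G$-invariant morphism
$f\colon X'\to X$ of complete varieties with $f^{-1}(U)=U'$. Let $\mathcal W_U$ be the
fibre of the restriction map from $\mathcal W$ on $X$ to the direct image of
$\mathcal W$ on $X\smallsetminus U$, and define $\mathcal W_{U'}$ on $X'$ similarly. We
compare the stalks of $\mathcal W_U$ and $Rf_*\mathcal W_{U'}$ at a strictly henselian
valuation ring $R$ over $X$, with field of fractions $K$. Both are zero unless
$\Spec K$ maps into $U$, which we now assume.

Let $\mathfrak p$ be the radical of the ideal of $R$ defined by $X\smallsetminus U$. Then
$R/\mathfrak p$ is zero or a strictly henselian valuation ring, and so the $i$th
cohomology group of the stalk of $\mathcal W_U$ is
\[
J^i(R)=\Ker(W_n\Omega^i_R\twoheadrightarrow W_n\Omega^i_{R/\mathfrak p}).
\]
Let $\tilde R$ be the integral closure of $R$ in $U'_K$. As $U'\to U$ is \'etale,
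$\Spec\tilde R\to X'_R$ is a limit of finite, finitely presented morphisms that are
isomorphisms over $U$. These do not change the cohomology of $\mathcal W_{U'}$.
Moreover, $\tilde R$ is a product of strictly henselian valuation rings, permuted
transitively by $G$. Thus the $i$th cohomology group of the stalk of
$Rf_*\mathcal W_{U'}$ is $J^i(\tilde R)$, and its $G$-invariants are $J^i(R')^{G'}$, where
$R'$ is one factor and $G'$ is its stabilizer.

The map $J^i(R)\to J^i(R')^{G'}$ is injective by (\ref{trace}a). Let $\alpha$ lie in the
second group. By (\ref{trace}b), $[G']\alpha\in W_n\Omega^i_R$. The image of this element in
$W_n\Omega^i_{R/\mathfrak p}$ becomes zero in the corresponding quotient of $R'$, which is an
extension of degree at most $[G]$, and so (\ref{trace}a) applies to it. We conclude
that the cokernel of $J^i(R)\to J^i(R')^{G'}$ is killed by $([G]!)^{i+2}$.

The higher cohomology of $G$ is killed by $[G]$. Hence each cohomology sheaf of the
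cone of $\mathcal W_U\to R\Gamma(G,Rf_*\mathcal W_{U'})$ is killed by an integer independent
of $n$. On taking cohomology and passing to the limit over $n$, we find that each
cohomology group of the cone of $D(U)\to R\Gamma(G,D(U'))$ has finite exponent. This
proves (b).
\end{proof}

\begin{corollary}\label{Dzeta}
Let $V$ be a variety.
\begin{enumerate}
\item For all $i$ and $r$, there is a $b$ such that $p^bH^iD^r(V)$ and
$p^bH^i_c(V,\Z_p(r))$ are finitely generated over $\Z_p$.
\item With determinants taken over $\Q_p$,
\[
\zeta(V,s)=\prod\nolimits_i\det(1-p^{-s}\varphi\mid H^iD(V)_\Q)^{(-1)^{i+1}}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The $\Z_p$-modules $M$ such that some $p^bM$ is finitely generated form a Serre
class. For $D$, apply (\ref{crys}), (\ref{dev}), and (\ref{Ddesc}). The remaining
statements follow, because the complexes (\ref{e4}) are killed by $p$.

(b) We regard $V$ as a variety over $\F_p$, and by (\ref{e5}) we may suppose it to be
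complete. Choose $Y_\bullet\to V$ as in (\ref{GS}), and let $M^\bullet$ be an equivalent
bounded complex of Chow motives. By (\ref{sharp}c), there is a spectral sequence with
$E_1^{mi}=H^i_{\mathrm{crys}}(Y_m)_\Q$ converging to the cohomology of $D(V)_\Q$. Its
$E_2$-term is the cohomology of the complexes $H^i_{\mathrm{crys}}(M^\bullet)$. The right
hand side of (b) is therefore the alternating product of the crystalline zeta
functions of the $M^m$. These equal the $\ell$-adic zeta functions, because the traces
of the powers of Frobenius on a Chow motive are intersection numbers. The same
spectral sequence in $\ell$-adic cohomology, together with Grothendieck's trace
formula, shows that the product is $\zeta(V,s)$.
\end{proof}

\section{The Motivic Cohomology Groups}

Fix $r\in\Z$, and let $\mathcal K(V)=R\Gamma_c(V,\hat\Z(r))\otimes\Q$. This theory has finite
descent. Away from $p$, the maps in (\ref{fd}a) are bijective and those in (\ref{fd}b)
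have kernel and cokernel killed by $[G]$. The $p$-component is the fibre of
$1-p^{-r}\varphi$ on $D_\Q$, and so Proposition \ref{Ddesc} applies.

\subsection{Ad\`elic cohomology of smooth projective varieties}

For $Y$ smooth and projective, let $A(Y)\subset H^{2r}\mathcal K(Y)$ be the $\Q$-span of the
classes of the algebraic cycles of codimension $r$. The next lemma is a variant of
Milne and Ramachandran 2004, Theorem 3.2.

\begin{lemma}\label{adelic}
Let $Y$ be smooth and projective.
\begin{enumerate}
\item The group $H^i\mathcal K(Y)$ is zero unless $i=2r$ or $2r+1$. The functors
$H^i\mathcal K$ and $A$ extend to Chow motives.
\item If $T^r(Y)$ holds, then the maps
$A(Y)\otimes_\Q\Af\to H^{2r}\mathcal K(Y)\xrightarrow{e}H^{2r+1}\mathcal K(Y)$ are bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
We regard $Y$ as a variety over $\F_p$, which multiplies $e$ by $a$. Let $E^i$ be the
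restricted product of the spaces $H^i(Y\otimes_{\F_p}\F,\Q_\ell(r))$ and
$H^i_{\mathrm{crys}}(Y)_\Q(r)$. Because the $\Z_\ell$-cohomology is torsion-free for almost
all $\ell$ (Gabber 1983), $E^i$ is a free $\Af$-module on which correspondences act (Milne
and Ramachandran 2004, \S2), and there are exact sequences
\[
0\to\Coker(1-\pi\mid E^{i-1})\to H^i\mathcal K(Y)\to\Ker(1-\pi\mid E^i)\to0,
\]
where $\pi$ is the Frobenius map. The characteristic polynomial of $\pi$ on $E^i$ has
rational coefficients, and its roots have absolute value $p^{i/2-r}$ (Deligne 1974; Katz
and Messing 1974). Thus $1-\pi$ is invertible for $i\ne2r$, which proves (a).

Factoring the characteristic polynomial over $\Q$, we get $E^{2r}=E'\oplus E''$ with $1-\pi$
nilpotent on $E'$ and invertible on $E''$. Each $l$-component of $E'$ has dimension equal
to the order $m$ of the pole of $\zeta(Y,s)$ at $r$. Under $T^r(Y)$ there are cycles
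$y_1,\dots,y_m$ of codimension $r$ and $y'_1,\dots,y'_m$ of dimension $r$, with rational
coefficients, such that $y_i\cdot y'_j=\delta_{ij}$. The classes of the $y_i$ then span a
free direct summand of $E'$ of rank $m$, which must be all of $E'$. Hence $\pi=1$ on $E'$,
and so $e$ is bijective. The coordinates of an algebraic class relative to the $y_i$ are
its intersection numbers with the $y'_i$, and so the $y_i$ form a $\Q$-basis of $A(Y)$.
\end{proof}

\subsection{Definition of the groups}

For a complete variety $X$, let $A(X)$ consist of the elements of $H^{2r}\mathcal K(X)$ whose
inverse image on every smooth projective $Y\to X$ lies in $A(Y)$. Put
\[
N=A^\sharp[-2r].
\]
By (\ref{sharp}), $N$ is a theory with finite descent, $N(Y)=A(Y)[-2r]$ for $Y$ smooth and
projective, and $\mathcal K\cong\mathcal K^\sharp$. By (\ref{adelic}a), the cohomology sheaves
of $\mathcal K$ for the proper topology vanish in degrees $<2r$. We therefore have a
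canonical morphism of theories
\[
N\to(H^{2r}\mathcal K)^\sharp[-2r]\to\mathcal K^\sharp\cong\mathcal K.
\]

\begin{definition}\label{defmot}
For a variety $V$, let $C(V)$ be the fibre product
\[
C(V)=R\Gamma_c(V,\hat\Z(r))\times_{\mathcal K(V)}N(V),
\]
and put
\[
R\Gamma_{\mot}(\bar V,\Z(r))=\varinjlim_nC(V_{k_n}),\qquad
R\Gamma_{\mot}(V,\Z(r))=R\Gamma(\Gamma_0,R\Gamma_{\mot}(\bar V,\Z(r))).
\]
The cohomology groups of these complexes are denoted $H^i_{\mot}(\bar V,\Z(r))$ and
$H^i_{\mot}(V,\Z(r))$.
\end{definition}

By construction, there is a spectral sequence (\ref{e1}), the groups are contravariant
for proper maps, and a closed subvariety gives rise to a long exact sequence. Because
$e^2=0$, cup product with $e$ makes the groups $H^i_{\mot}(V,\Z(r))$ into a complex. When its
cohomology groups are finite, the alternating product of their orders is denoted
$\chi^\times(V,\Z(r))$.

\begin{proposition}\label{structure}
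Let $V$ be a variety.
\begin{enumerate}
\item The derived profinite completion of $R\Gamma_{\mot}(V,\Z(r))$ is $R\Gamma_c(V,\hat\Z(r))$,
compatibly with $e$.
\item The map $(x,y)\mapsto x+ey$ is an isomorphism
\[
H^iN(V)\oplus H^{i-1}N(V)\to H^i_{\mot}(V,\Z(r))_\Q .
\]
In particular, the complex $(H^\bullet_{\mot}(V,\Z(r))_\Q,e)$ is exact.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $N$ and $\mathcal K$ are $\Q$-linear, $C(V)/m=R\Gamma_c(V,\hat\Z(r))/m$ and
$C(V)_\Q=N(V)$. For discrete torsion modules, the cohomology of $\Gamma_0$ agrees with that
of the Galois group of $\F/k$, and so (a) follows from Galois descent. By finite descent,
$H^iN(V)$ is the space of invariants in $\varinjlim H^iN(V_{k_n})$. This limit is a
$\Q$-vector space on which $\Gamma_0$ acts with finite orbits, and so its invariants map
isomorphically onto its coinvariants. This gives (b).
\end{proof}

\begin{remark}\label{weil}
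Let $Y$ be smooth and projective, and let $r\ge0$. The \'etale hypercohomology of Bloch's
complex $\Z(r)$ on $Y$ has completion $R\Gamma(Y,\hat\Z(r))$ (Geisser and Levine 2000, 2001).
Rationally it lies in degrees $\le2r$, with $CH^r(Y)_\Q$ in degree $2r$. It therefore maps to
$C(Y)$, and the map is a quasi-isomorphism with finite coefficients and is surjective on
rational cohomology. It follows that $H^i_{\mot}(Y,\Z(r))$ is the quotient of the
Weil-\'etale motivic cohomology group of Lichtenbaum and Geisser by a uniquely divisible
subgroup.
\end{remark}

\section{Cohomology and Zeta Functions: Local Case}

\subsection{Statement of the theorem}

\begin{theorem}\label{local}
Let $V$ be a variety, and let $l$ be a prime such that the complex
$(H^\bullet_c(V,\Z_l(r))_\Q,e)$ is exact. When $l=p$, assume also that $h^{ij}(V)$ is finite for
$0\le i\le r$ and all $j$.
\begin{enumerate}
\item The $\Z_l$-modules $H^i_c(V,\Z_l(r))$ are finitely generated, and the order of
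$\zeta(V,s)$ at $r$ is $\sum(-1)^ii\rank H^i_c(V,\Z_l(r))$.
\item Let $\chi_l^\times$ be the alternating product of the orders of the cohomology groups of
$(H^\bullet_c(V,\Z_l(r)),e)$. Then
\[
|\zeta^*(V,r)|_l^{-1}=\begin{cases}\chi_l^\times&l\ne p,\\
\chi_p^\times\cdot q^{\chi(V,\mathcal O,r)}&l=p.\end{cases}
\]
\end{enumerate}
\end{theorem}

The case $l\ne p$ is well known. For $V$ smooth and complete, the case $l=p$ is due to Milne
(1986), and proofs by way of the Nygaard filtration can be found in Hyslop 2024 and Mondal
2025. The new difficulty is that the hypothesis does not force the torsion in $H^iD(V)$ to
be finite.

\subsection{A lemma on indices}

The following extends a lemma of Tate (1966, \S5).

\begin{lemma}\label{index}
Let $\iota,\phi\colon P\to Q$ be homomorphisms of $\Z_l$-modules such that $z(\iota)$ is defined
and $l^bP$, $l^bQ$ are finitely generated for some $b$. Assume either that $P$ and $Q$ are
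finitely generated, or that there are maps $\iota'\colon P'\to P$ and $\phi'\colon P'\to Q$ with
$z(\iota')$ defined and $\phi\iota'=l\phi'$. Then the kernel and cokernel of $\psi=\iota-\phi$ are
finitely generated. If the map $f\colon\Ker\psi\to\Coker\psi$ induced by $\iota$ becomes bijective
over $\Q$, then $1$ is not a multiple root of the minimum polynomial of $\phi\iota^{-1}$ on
$Q_\Q$, and
\[
z(f)=z(\iota)\cdot\Bigl|\prod\nolimits_{\alpha\ne1}(1-\alpha)\Bigr|_l ,
\]
where $\alpha$ runs over the eigenvalues of $\phi\iota^{-1}$.
\end{lemma}

\begin{proof}
We use a subscript $t$ for torsion submodules and a bar for torsion-free quotients. The snake
lemma shows that $z(\iota)=z(\iota_t)z(\bar\iota)$. We claim that $z(\psi_t)$ is defined and equals
$z(\iota_t)$. In the first case, both numbers are $[P_t]/[Q_t]$. In the second, we may compose
with $\iota'_t$, and so suppose that $\phi_t$ is divisible by $l$. Then $\psi_t$ and $\iota_t$
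induce the same maps
\[
l^jP_t/l^{j+1}P_t\to l^jQ_t/l^{j+1}Q_t .
\]
These have finite kernel and cokernel, because $\iota_t$ is an isomorphism modulo finite groups.
As the filtrations are finite, the claim follows.

The first assertion now follows from the exact sequence
\begin{multline*}
0\to\Ker\psi_t\to\Ker\psi\to\Ker\bar\psi\\
\to\Coker\psi_t\to\Coker\psi\to\Coker\bar\psi\to0,
\end{multline*}
which also shows that $z(f)=z(\psi_t)z(\bar f)$ when $f_\Q$ is bijective. We may therefore suppose
that $\iota$ is an inclusion of lattices. Let $L=\Ker\psi$. The bijectivity of $f_\Q$ means that
$Q_\Q=L_\Q\oplus\psi(P)_\Q$, which is the assertion on the minimum polynomial. Put $L'=Q\cap L_\Q$.
Then $f$ is injective, and
\begin{align*}
[\Coker f]&=(L':L)\cdot(Q/L':\psi(P/L))\\
&=(L':L)\cdot(Q/L':P/L)\cdot\Bigl|\prod\nolimits_{\alpha\ne1}(1-\alpha)\Bigr|_l^{-1}.
\end{align*}
The product of the first two factors is $(Q:P)=z(\iota)^{-1}$.
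\end{proof}

\subsection{Proof of Theorem \ref{local}}

Let $\rho_i$ be the rank of $e\colon H^i_c(V,\Z_l(r))_\Q\to H^{i+1}_c(V,\Z_l(r))_\Q$; for $l=p$ it is
finite by (\ref{Dzeta}a). By exactness, $H^i_c(V,\Z_l(r))$ has rank $\rho_i+\rho_{i-1}$, and so the
sum in (a) equals $\rho=\sum(-1)^{i+1}\rho_i$.

When $V$ is regarded as a variety over $\F_p$, the class $e$ is multiplied by $a$, and so
$\chi^\times_l$ is multiplied by $|a^{\rho}|_l^{-1}$. The zeta function and $q^{\chi(V,\mathcal O,r)}$
are unchanged, and $1-q^{r-s}\sim a(1-p^{r-s})$. It therefore suffices to treat the case $q=p$.

For $l\ne p$, let $P^i=Q^i=H^i_c(V_\F,\Z_l(r))$, let $\iota^i$ be the identity map, and let $\phi^i$ be
the geometric Frobenius. For $l=p$, let
\[
P^i=H^iD^r(V),\quad Q^i=H^iD(V),\quad P'^i=H^iD^{r+1}(V),
\]
with $\phi^i$ and $\phi'^i$ induced by $\varphi_r$ and $\varphi_{r+1}$. In this case the complexes
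(\ref{e4}) have finite cohomology by assumption, and so $P'^i\to P^i$ and
$\iota^i\colon P^i\to Q^i$ have finite kernel and cokernel. In view of (\ref{Dzeta}a), Lemma
\ref{index} applies in both cases. There are exact sequences
\[
0\to\Coker\psi^{i-1}\to H^i_c(V,\Z_l(r))\to\Ker\psi^i\to0,
\]
and so the middle terms are finitely generated.

For $V=\Spec\F_p$ and $r=0$, the boundary of $1\in Q^0$ generates $H^1(\F_p,\Z_l)$, and so it is a
unit multiple of $e$. As the boundary maps are compatible with products, cup product with $e$ is,
up to a unit, the composite
\[
H^i_c(V,\Z_l(r))\twoheadrightarrow\Ker\psi^i\xrightarrow{f^i}\Coker\psi^i
\hookrightarrow H^{i+1}_c(V,\Z_l(r)).
\]
Thus the $i$th cohomology group of the complex in (b) is an extension of $\Ker f^i$ by
$\Coker f^{i-1}$. It follows that each $f^i_\Q$ is bijective, and that
$\chi^\times_l=\prod z(f^i)^{(-1)^i}$.

Let $\pi^i=\phi^i(\iota^i)^{-1}$. By Grothendieck's trace formula when $l\ne p$, and by (\ref{Dzeta}b)
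when $l=p$,
\[
\zeta(V,s)=\prod\nolimits_i\det(1-p^{r-s}\pi^i\mid Q^i_\Q)^{(-1)^{i+1}}.
\]
According to Lemma \ref{index}, the eigenvalue $1$ of $\pi^i$ has multiplicity $\rho_i$, which proves
(a), and
\[
|\zeta^*(V,r)|_l^{-1}=\chi_l^\times\cdot\prod\nolimits_iz(\iota^i)^{(-1)^{i+1}}.
\]
The last product is $1$ when $l\ne p$. When $l=p$, it is the alternating product of the orders of the
cohomology groups of the cone of $D^r(V)\to D(V)$. By (\ref{e4}), this cone has a finite filtration in
which $R\Gamma_c(V,\Omega^i)[-i]$ occurs $r-i$ times for $0\le i<r$. The product is therefore
$p^{\chi(V,\mathcal O,r)}$.\qed

\section{Cohomology and Zeta Functions: Global Case}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $V$ be a separated scheme of finite type over $\F_q$, and let $r\in\Z$. Assume that $T^r(Y)$ holds
for all smooth projective varieties $Y$ over $\F_q$ with $\dim Y\le\dim V$.
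\begin{enumerate}
\item The groups $H^i_{\mot}(V,\Z(r))$ are zero for almost all $i$, and there is a $b$ such that the
groups $p^bH^i_{\mot}(V,\Z(r))$ are finitely generated. For every prime $l$, including $p$,
\[
H^i_{\mot}(V,\Z(r))\otimes\Z_l\cong H^i_c(V,\Z_l(r)).
\]
\item The ranks $r_i$ of these groups satisfy $\sum(-1)^ir_i=0$.
\item The order of $\zeta(V,s)$ at $s=r$ is $\rho=\sum(-1)^ii\,r_i$.
\item The cohomology groups of the complex $(H^\bullet_{\mot}(V,\Z(r))[1/p],e)$ are finite, and the
alternating product of their orders equals $\zeta^*(V,r)$ up to sign and a power of $p$.
\item Suppose that $h^{ij}(V)$ is finite for $0\le i\le r$ and all $j$. Then the groups
$H^i_{\mot}(V,\Z(r))$ are finitely generated, $\chi^\times(V,\Z(r))$ is defined, and
\[
\zeta(V,s)\sim\pm\chi^\times(V,\Z(r))\cdot q^{\chi(V,\mathcal O,r)}\cdot(1-q^{r-s})^\rho
\quad\text{as }s\to r.
\]
\end{enumerate}
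\end{theorem}

\begin{proof}
Write $H^i=H^i_{\mot}(V,\Z(r))$. By (\ref{structure}a), there is a morphism of theories
\begin{equation}\label{e6}
R\Gamma_{\mot}(-,\Z(r))\otimes\hat\Z\to R\Gamma_c(-,\hat\Z(r))
\end{equation}
that is a quasi-isomorphism modulo every $m$. After tensoring with $\Q$, both sides have finite descent,
and by (\ref{structure}b) the map on cohomology is
\[
(H^iN\oplus H^{i-1}N)\otimes_\Q\Af\to H^i\mathcal K,\qquad(x,y)\mapsto x+ey.
\]
This is bijective on the smooth projective varieties of dimension at most $\dim V$ by Lemma \ref{adelic},
and hence on $V$ by Lemma \ref{dev}. Therefore (\ref{e6}) is a quasi-isomorphism on $V$:
\[
H^i\otimes\hat\Z\cong\prod\nolimits_lH^i_c(V,\Z_l(r)).
\]
This gives the isomorphisms in (a). It also shows that $H^i$ has finite rank, and that it vanishes for
almost all $i$.

Let $H'$ be a finitely generated subgroup of $H^i$ with torsion quotient. Then
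\[
H^i/H'\cong(H^i/H')\otimes\hat\Z\cong\prod\nolimits_lH^i_c(V,\Z_l(r))/(H'\otimes\Z_l).
\]
Because this product is a torsion group, almost all its factors are zero. The factors with $l\ne p$ are
finite. The factor at $p$ has finite exponent by (\ref{Dzeta}a). This completes the proof of (a).

By (\ref{structure}b), the complex $(H^\bullet_\Q,e)$ is exact. This implies (b), and it shows that the
hypothesis of exactness in Theorem \ref{local} holds for every $l$. Statements (c) and (d) follow from that
theorem for the primes $l\ne p$. Under the assumption of (e), the theorem also applies to $p$. It shows that
the factor at $p$ above is finite, so that $H^i$ is finitely generated. Then
$\chi^\times(V,\Z(r))=\prod_l\chi_l^\times$, and the product formula completes the proof.
\end{proof}

\begin{remark}\label{quot}
The Tate conjecture was used only to show that (\ref{e6}) is a rational quasi-isomorphism on $V$. For $V$
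smooth and projective, $T^r(V)$ suffices. For the quotient of a smooth projective $Y$ by any finite group $G$,
$T^r(Y)$ suffices, because $\Phi^\sharp(Y/G)=\Phi^\sharp(Y)^G$ for $\Q$-linear $\Phi$ by the proof of
(\ref{sharp}a). The Tate conjecture for abelian varieties over finite fields has recently been announced
(OpenAI 2026).
\end{remark}

\subsection{The hypotheses of the theorem}

\begin{proposition}\label{finite}
The numbers $h^{ij}(V)$ are all finite if every integral variety of dimension at most $\dim V$ is birational
to a smooth complete variety. In particular, they are finite when $\dim V\le3$.
\end{proposition}

\begin{proof}
By (\ref{e5}) and induction on the dimension, we may suppose that $V$ is integral, and then replace it with
any birational variety. Now apply (\ref{crys}). Smooth complete models exist in dimensions $\le3$ by Cossart
and Piltant 2019.
\end{proof}

\begin{corollary}\label{cases}
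Let $V$ be a variety.
\begin{enumerate}
\item For $r\le0$ and for $r\ge\dim V$, Theorem \ref{main} holds without assuming the Tate conjecture.
\item If $\dim V\le3$ and $T^1(Y)$ holds for all smooth projective $Y$ of dimension $\le3$, then, for every
$r$, the groups $H^i_{\mot}(V,\Z(r))$ are finitely generated and satisfy (\ref{e2}).
\end{enumerate}
\end{corollary}

\begin{proof}
For a connected $Y$, the statement $T^r(Y)$ is true when $r\le0$ or $r\ge\dim Y$, and it is equivalent to
$T^{\dim Y-r}(Y)$ by the functional equation.
\end{proof}

Finally, the Tate conjecture cannot be omitted from Theorem \ref{main}.

\begin{proposition}\label{converse}
Let $Y$ be smooth and projective. If the $\Z[1/p]$-modules $H^i_{\mot}(Y,\Z(r))[1/p]$ are finitely generated
for all $i$ and $r$, then $T^r(Y)$ holds for all $r$.
\end{proposition}

\begin{proof}
Finite generation and (\ref{structure}a) give $H^i_{\mot}(Y,\Z(r))\otimes\Z_\ell\cong H^i(Y,\Z_\ell(r))$. By
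(\ref{structure}b), the algebraic classes then span the Galois invariants in $H^{2r}(Y_\F,\Q_\ell(r))$, and the
invariants map isomorphically onto the coinvariants. As this holds for all $r$, it implies $T^r(Y)$ by Tate
1994, 2.9.
\end{proof}

\section*{References}
\footnotesize

Balkan, S., and Schreieder, S., Cycle conjectures and birational invariants over finite fields.
arXiv:2406.14438, 2024.

Bhatt, B., and Lurie, J., Absolute prismatic cohomology. arXiv:2201.06120, 2022.

Bhatt, B., Morrow, M., and Scholze, P., Topological Hochschild homology and integral $p$-adic Hodge theory.
Publ. Math. IH\'ES 129 (2019), 199--310.

Bloch, S., Algebraic $K$-theory and crystalline cohomology. Publ. Math. IH\'ES 47 (1977), 187--268.

Bondarko, M. V., $\Z[1/p]$-motivic resolution of singularities. Compos. Math. 147 (2011), 1434--1446.

Cossart, V., and Piltant, O., Resolution of singularities of arithmetical threefolds. J. Algebra 529 (2019),
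268--535.

Costeanu, V., On the $2$-typical de Rham--Witt complex. Doc. Math. 13 (2008), 413--452.

Deligne, P., La conjecture de Weil. I. Publ. Math. IH\'ES 43 (1974), 273--307.

Elmanto, E., Hoyois, M., Iwasa, R., and Kelly, S., Cdh descent, cdarc descent, and Milnor excision. Math. Ann.
379 (2021), 1011--1045.

Elmanto, E., and Morrow, M., Motivic cohomology of equicharacteristic schemes. arXiv:2309.08463, 2023.

Gabber, O., Sur la torsion dans la cohomologie $l$-adique d'une vari\'et\'e. C. R. Acad. Sci. Paris S\'er. I
Math. 297 (1983), 179--182.

Gabber, O., and Kelly, S., Points in algebraic geometry. J. Pure Appl. Algebra 219 (2015), 4667--4680.

Geisser, T., Weil-\'etale cohomology over finite fields. Math. Ann. 330 (2004), 665--692.

Geisser, T., Arithmetic cohomology over finite fields and special values of $\zeta$-functions. Duke Math. J. 133
(2006), 27--57.

Geisser, T., and Levine, M., The $K$-theory of fields in characteristic $p$. Invent. Math. 139 (2000), 459--493.

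Geisser, T., and Levine, M., The Bloch--Kato conjecture and a theorem of Suslin--Voevodsky. J. Reine Angew. Math.
530 (2001), 55--103.

Gillet, H., and Soul\'e, C., Motivic weight complexes for arithmetic varieties. J. Algebra 322 (2009), 3088--3141.

Hyslop, L., Special values without semi-simplicity via K-theory. arXiv:2404.18367, 2024.

Illusie, L., Complexe de de Rham--Witt et cohomologie cristalline. Ann. Sci. \'Ecole Norm. Sup. (4) 12 (1979),
501--661.

Jannsen, U., Mixed motives and algebraic $K$-theory. Lecture Notes in Mathematics, 1400. Springer-Verlag, Berlin,
1990.

de Jong, A. J., Families of curves and alterations. Ann. Inst. Fourier 47 (1997), 599--621.

Katz, N. M., and Messing, W., Some consequences of the Riemann hypothesis for varieties over finite fields.
Invent. Math. 23 (1974), 73--77.

Kelly, S., and Morrow, M., $K$-theory of valuation rings. Compos. Math. 157 (2021), 1121--1142.

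Lichtenbaum, S., The Weil-\'etale topology on schemes over finite fields. Compos. Math. 141 (2005), 689--702.

Milne, J. S., Values of zeta functions of varieties over finite fields. Amer. J. Math. 108 (1986), 297--360.

Milne, J. S., and Ramachandran, N., Integral motives and special values of zeta functions. J. Amer. Math. Soc. 17
(2004), 499--555. (Numbering as in arXiv:math/0204065.)

Milne, J. S., and Ramachandran, N., Motivic complexes and special values of zeta functions. arXiv:1311.3166, 2013.

Milne, J. S., and Ramachandran, N., The $p$-cohomology of algebraic varieties and special values of zeta functions.
J. Inst. Math. Jussieu 14 (2015), 801--835.

Mondal, S., Zeta function of F-gauges and special values. arXiv:2501.05027, 2025.

OpenAI, The rational Hodge conjecture for CM abelian varieties. Preprint, github.com/openai/math, 2026.

Perry, A., and Schreieder, S., Resolution of singularities in large characteristic. In: Report on the first Jane
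Street Math+AI Workshop, arXiv:2612.50916, 2026.

R\"ulling, K., The generalized de Rham--Witt complex over a field is a complex of zero-cycles. J. Algebraic Geom. 16
(2007), 109--169.

Tate, J., On the conjectures of Birch and Swinnerton-Dyer and a geometric analog. S\'eminaire Bourbaki, Expos\'e 306,
1966.

Tate, J., Conjectures on algebraic cycles in $\ell$-adic cohomology. Motives (Seattle, WA, 1991), 71--83, Proc.
Sympos. Pure Math., 55, Part 1, Amer. Math. Soc., Providence, RI, 1994.

\end{document}
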